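\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[defin]{Example}
\newtheorem{remark}[defin]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sProj}{\mathcal{P}roj\,}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
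\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rk}{rk}
\newcommand{\QG}{\Def^{\mathrm{QG}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title[Reconstruction Algebras and Deformations]{\textsc{Reconstruction Algebras and Deformations of Quotient Singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a finite subgroup $G$ of $\GL(2,\C)$ the versal deformation space of $\C^2/G$ can have many irreducible components. We attach to every component a set of irreducible representations of $G$, generalizing Wunram's special representations, and prove that the normalized component is the space of central deformations of the corresponding corner of the skew group ring. For the Artin component we also give equations. The minimal resolution of any rational surface singularity is a complete intersection in a moduli space attached to the quiver of its reconstruction algebra, and for quotient singularities the versal simultaneous resolution is obtained by setting relations equal to scalars. This extends the construction of Kronheimer and Cassens--Slodowy from $\SL(2,\C)$ to $\GL(2,\C)$.
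\end{abstract}
\maketitle
\parindent 20pt
\parskip 0pt

\tableofcontents

\section{Introduction}
One of the best things about the preprojective relations is how easily they deform. If $G\leq\SL(2,\C)$ is finite, then setting each relation on the McKay quiver equal to a scalar produces the versal deformation of $\C^2/G$, up to a Weyl group cover, together with its simultaneous resolution \cite{Kronheimer,CS,CBH}. So the representations of $G$ know the whole deformation theory.

For $G\leq \GL(2,\C)$ two things go wrong. The relations on the McKay quiver run from $\rho$ to $\rho\otimes\det$, so they cannot be set equal to scalars. Worse, the deformation space breaks into components \cite{KSB}, and only the Artin component admits a simultaneous resolution. Riemenschneider \cite{Riemenschneider} began the search for a replacement, by extracting the Artin component of a cyclic quotient from the McKay quiver and the special representations of Wunram \cite{Wunram}. The natural home for this is Wemyss' reconstruction algebra, the endomorphism ring of the special CM modules \cite{WemyssA,WemyssGL2,WemyssD1,WemyssD2}. Karmazyn \cite{KarmazynDef} showed that it deforms along with the minimal resolution, and Makonzi found the deformed relations for cyclic groups \cite{MakonziA} and for a class of determinantal singularities \cite{MakonziDet}. None of these constructions reaches the other components. For cyclic groups those have been related to deformations of a finite dimensional algebra, by Kawamata \cite{KawamataSOD} and Tevelev--Urz\'ua \cite{TU}.

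The main result of this paper, Theorem~\ref{main}, is that \emph{every component has its own special representations}. For every finite small $G\leq\GL(2,\C)$ and every component of the deformation space of $\C^2/G$ we define a set $I$ of irreducible representations, and so a corner $A_I=e_I(\C[[x,y]]\#G)e_I$ of the skew group ring. The deformations of $A_I$ in which the invariant ring stays commutative are unobstructed, and their base is the normalization of the given component. The deformed algebra is a noncommutative resolution of the total space, and $A_I$ reconstructs the partial resolution which Koll\'ar and Shepherd-Barron attach to the component.

Our second result, Theorem~\ref{artin}, gives equations for the Artin component. Take any rational surface singularity and any minimal presentation of its reconstruction algebra. We show that the cyclic relations at the extended vertex are redundant on the moduli space, and that the other relations cut out the minimal resolution as a complete intersection. They can therefore be perturbed freely, and every deformation of the resolution arises this way. For a quotient singularity it is enough to set the remaining cyclic relations equal to scalars, just as for $\SL(2,\C)$. In particular the relations of \cite{WemyssD1,WemyssD2} now give explicit simultaneous resolutions for all dihedral groups.

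The special bundles are built by universal extensions, as in \cite{Wunram,VdB}, but on the canonical covering stack of a partial resolution, whose use for derived categories is due to Kawamata \cite{KawamataFlip}. The point is that the powers of the canonical bundle have extensions in one direction only, so the procedure of Hille and Perling \cite{HP} terminates. To get from the algebra back to the geometry we take tensor powers of the dualizing bimodule, an idea borrowed from \cite{BO,Minamoto}. For special CM modules on partial resolutions dominated by the minimal one see \cite{IKWY,Uehara}, and for recent work on tilting bundles in relative dimension one see \cite{Tomonaga}. We should stress that the classification of components in \cite{KSB} is an input, and that away from the Artin component we do not give a general formula for the deformed relations.

Section 2 fixes notation and collects the results we quote. Section 3 treats an arbitrary component and Section 4 treats the Artin component; they can be read independently. Section 5 works through three groups.

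In a quiver, $ab$ is the path \textbf{$a$ followed by $b$}, and maps are composed in the same order. The ground field is $\C$. Deformation spaces are formal, so we do not distinguish between a singularity and its completion.

\section{Partial resolutions and special CM modules}
Throughout, $(R,\mathfrak m)$ is a complete local rational surface singularity, with punctured spectrum $U$ and minimal resolution $X$. The exceptional curves are $E_i$, their sum is $E$, and the fundamental cycle is $Z=\sum z_iE_i$. Put
\[
b_i=-E_i^2,\qquad a_i=-Z\cdot E_i,\qquad c_i=(K_X+Z)\cdot E_i=b_i-2-a_i ,
\]
and write $c_\pm=\max(\pm c,0)$. Since $\chi(\cO_Z)=1$ we have $\sum z_ic_i=-2$.

\begin{thm}\cite{Wunram,VdB}\label{wunram}
For each $i$ there is a unique indecomposable globally generated bundle $\cV_i$ on $X$ with $H^1(\cV_i^\vee)=0$ and $\deg\cV_i|_{E_j}=\delta_{ij}$. It has rank $z_i$. If $\cV_\star=\cO_X$, then $\cV=\cV_\star\oplus\bigoplus_i\cV_i$ and its dual are tilting bundles.
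\end{thm}

The modules $R$ and $H^0(\cV_i)$ are the indecomposable special CM modules, and $\Lambda=\End_X(\cV)$ is the reconstruction algebra.

\begin{thm}\cite[\S3]{WemyssGL2}\label{quiver}
In a minimal presentation of $\Lambda$ as a quotient of a completed path algebra $\C\hat Q$, the arrows and relations are as follows, where $i\neq j$ and $i,j\neq\star$.
\[
\begin{array}{c|ccccc}
& i\to j& i\to i& i\to\star&\star\to i&\star\to\star\\ \hline
\mbox{arrows}&E_i\cdot E_j&0&a_i&(c_i)_-&0\\
\mbox{relations}&0&b_i-1&0&(c_i)_+&-Z^2-1
\end{array}
\]
The simple representations $S_i$ with $i\neq\star$ have projective dimension $2$.
\end{thm}

If $R=\C[[x,y]]^G$ with $G\leq\GL(2,\C)$ finite and small, then the indecomposable CM modules are the $M_\rho=(\C[[x,y]]\otimes\rho)^G$ with $\rho$ irreducible \cite{Auslander}. For a set $I$ of irreducible representations we write
\[
A_I:=\End_R\Big(\bigoplus_{\rho\in I}M_\rho\Big).
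\]
This is the corner $e_I(\C[[x,y]]\#G)e_I$ for an idempotent $e_I\in\C G$.

A \emph{partial resolution} is a projective birational morphism $W\to\Spec R$ with $W$ normal. Then $H^1(\cO_W)=0$, the singularities of $W$ are rational and so $\mathbb Q$-factorial, and nef line bundles on $W$ are globally generated \cite[1.2, 17.1, 12.1]{Lipman}. Also $W$ has a globally generated tilting bundle $\cV_W$ \cite[\S3.2]{VdB}. We write $n_p$ for the index of $K_W$ at a closed point $p$, and fix $\ell\geq1$ with $\ell K_W$ Cartier.

\begin{defin}
The canonical stack of $W$ is $\cW=[\Spec_W(\bigoplus_{j\in\mathbb Z}\cO_W(jK_W))/\mathbb G_m]$. We denote the map to its coarse space by $c\colon\cW\to W$.
\end{defin}

Near $p$ this is the quotient of the index one cover by $\mu_{n_p}$. We use the following standard facts, for which see \cite{KawamataFlip,Hacking,AH}.\\
1. The stack $\cW$ is Gorenstein. Its dualizing line bundle $\omega$ satisfies $c_*\omega^j=\cO_W(jK_W)$, and every character of $\mu_{n_p}$ is the fibre at $p$ of a power of $\omega$.\\
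2. The functor $c_*$ is exact. Hence for a coherent sheaf $H^1$ has finite length and $H^2$ vanishes. A sheaf $F$ is zero if $c_*(F\otimes\omega^{-j})=0$ for all $0\leq j<\ell$.\\
3. For a vector bundle $F$, duality gives $\RHom_R(\RG(F),\omega_R)\cong\RG(F^\vee\otimes\omega)$.\\
4. If $K_W$ is ample then $\cW=\sProj\bigoplus_{j\geq0}H^0(\omega^j)$, where for a graded ring $S$ we put $\sProj S=[(\Spec S\setminus V(S_+))/\mathbb G_m]$.\\
5. The $\mathbb Q$-Gorenstein deformations of $W$ are the same as the flat deformations of $\cW$. We denote this functor by $\QG(W)$. Taking global functions gives a map $\QG(W)\to\Def(R)$.

A singularity is of \emph{class T} if it is a rational double point or has the form $(uv=w^{dn})/\mu_n$, with weights $(1,-1,a)$ and $(a,n)=1$. A \emph{P-resolution} is a partial resolution with $K_W$ ample whose singularities are of class T.

\begin{thm}\cite[\S3]{KSB}, \cite{BC}\label{ksb}
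Let $R$ be a quotient singularity and $W$ a P-resolution. Then $\QG(W)$ is smooth, and so is its map to the product of the $\mathbb Q$-Gorenstein deformation spaces of the singular points of $W$. The map $\QG(W)\to\Def(R)$ is the normalization of an irreducible component of $\Def(R)_{\mathrm{red}}$, and this gives a bijection between P-resolutions and components.
\end{thm}

The Artin component belongs to the P-resolution obtained from $X$ by contracting all $(-2)$-curves. It exists for every rational surface singularity.

\begin{thm}\cite{Artin,Wahl}\label{res}
The space $\Def(X)$ is smooth with tangent space $H^1(T_X)$. It is a Galois cover of the Artin component, with group the product of the Weyl groups of the maximal connected configurations of $(-2)$-curves.
\end{thm}

Finally there is an exact sequence
\begin{equation}\label{log}
0\to H^1(T_X(-\log E))\to H^1(T_X)\to\bigoplus_iH^1(N_{E_i/X})\to0
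\end{equation}
whose last term has dimension $\sum(b_i-1)$. For quotient singularities the first term is zero \cite{Laufer,BKR}.

\section{The reconstruction algebra of an arbitrary component}
In this section we define the special CM modules of a partial resolution $W$ with $K_W$ nef, and when $K_W$ is ample we compute the deformations of their endomorphism ring.

\begin{defin}\label{special}
Let $\cU\subseteq\coh\cW$ be the smallest class which contains $\omega^j$ for all $j\geq0$ and is closed under quotients and extensions. A vector bundle $\cM$ on $\cW$ is special if
\[
\cM\in\cU\quad\mbox{and}\quad H^1(\cM^\vee\otimes\omega^j)=0\mbox{ for all }j\geq0 .
\]
An $R$-module is $W$-special if it is isomorphic to $H^0(\cM)$ for a special bundle $\cM$. For a quotient singularity, $I_W$ is the set of irreducible $\rho$ such that $M_\rho$ is $W$-special.
\end{defin}

\begin{example}
If $W=X$ then $\omega$ is globally generated, so $\cU$ consists of the globally generated sheaves and we recover Wunram's definition.
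\end{example}

\begin{example}
The singularity $\frac14(1,1)$ has two components. Write $j$ for the module of power series of weight $j$. The Artin component has $W=X$ and $I_W=\{0,1\}$. The other has $W=\Spec R$ and $I_W=\{0,2\}$. Its algebra is $\big(\C[[u,v,w]]/(uv-w^2)\big)\#\mu_2$, and the component is obtained by changing the relation to $uv-w^2=t$.
\end{example}

\begin{remark}\label{dominated}
Suppose $W$ is dominated by $X$. Then each $\omega^j$ with $j\geq0$ is generated by its sections away from finitely many closed points, and $\cU$ consists of the sheaves with this property. So only the condition $H^1(\cM^\vee)=0$ has to be checked, and $H^0(\cV_i)$ is $W$-special whenever $E_i$ survives on $W$. However P-resolutions need not be dominated by $X$. All sections of $\omega$ can then vanish along an exceptional curve, and this is why the definition involves all $j$.
\end{remark}

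\begin{lemma}\label{vanishing}
Suppose $K_W$ is nef. Then\\
\textnormal{(i)} $H^1(\omega^j)=0$ for all $j\geq0$.\\
\textnormal{(ii)} $\cU\otimes\omega\subseteq\cU$.\\
\textnormal{(iii)} If $\cM$ is a vector bundle with $\Ext^1(\cM,\omega^j)=0$ for $0\leq j<\ell$, then $\Ext^1(\cM,F)=0$ for all $F\in\cU$.
\end{lemma}
\begin{proof}
(i) The case $j=0$ is rationality. For $j\geq1$ take a log resolution $\pi\colon Y\to W$ and put $L=\cO_Y(K_Y+\lceil(j-1)\pi^*K_W\rceil)$. Relative Kawamata--Viehweg vanishing gives $H^1(Y,L)=0$, hence $H^1(W,\pi_*L)=0$. Since $\pi_*L\subseteq\cO_W(jK_W)$ has cokernel of finite length, the claim follows.

(ii) The functor $-\otimes\omega$ is exact and sends generators of $\cU$ to generators.

(iii) The sheaves $F$ with $\Ext^1(\cM,F)=0$ are closed under extensions, and under quotients because $H^2$ vanishes. As $\omega^\ell$ is globally generated, $\omega^{j+\ell}$ is a quotient of a sum of copies of $\omega^j$. So these sheaves include all the generators of $\cU$.
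\end{proof}

\begin{thm}\label{tilting}
Let $W$ be a partial resolution of a rational surface singularity, with $K_W$ nef and with $t$ exceptional curves.\\
\textnormal{(i)} There are finitely many indecomposable special bundles, $\cO$ is one of them, and their sum $\cT$ is a tilting bundle. If $A=\End(\cT)$ then $D^b(\coh\cW)\simeq D^b(\mathrm{mod}\,A)$.\\
\textnormal{(ii)} The functor $H^0$ embeds the special bundles fully faithfully into the CM $R$-modules. Thus $A$ is the endomorphism ring of the sum of the indecomposable $W$-special modules.\\
\textnormal{(iii)} The number of these is $1+t+\sum_p(n_p-1)$.
\end{thm}
\begin{proof}
(i) By Lemma~\ref{vanishing}(i), $\cO$ is special and
\begin{equation}\label{directed}
\Ext^1(\omega^j,\omega^k)=0\quad\mbox{whenever }j\leq k .
\end{equation}
Let $F\in\cU$ be a vector bundle. Put $F_\ell=F$, and for $j=\ell-1,\dots,0$ in turn let
\[
0\to(\omega^j)^{\oplus m_j}\to F_j\to F_{j+1}\to0
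\]
be the extension given by a minimal set of generators of the $R$-module $\Ext^1(F_{j+1},\omega^j)$. By \eqref{directed} with $k=j$ we get $\Ext^1(F_j,\omega^j)=0$. By \eqref{directed} with $k>j$, the vanishing of $\Ext^1(-,\omega^k)$ achieved at earlier steps is preserved. Since $F_0\in\cU$, Lemma~\ref{vanishing}(iii) shows that $F_0$ is special.

Apply this to $F=\omega^k$ and to $F=\omega^k\otimes c^*\cV_W$ for $0\leq k<\ell$, and let $\cT'$ be the sum of the resulting special bundles. When $F=\omega^k$ we have $m_j=0$ for $j\geq k$. So by induction on $k$ the thick subcategory generated by $\cT'$ contains $\cO,\omega,\dots,\omega^{\ell-1}$, and therefore also each $\omega^k\otimes c^*\cV_W$. Now for any complex $K$ of quasi-coherent sheaves
\[
\RHom(\omega^k\otimes c^*\cV_W,K)=\RHom_W(\cV_W,c_*(K\otimes\omega^{-k})).
\]
Since $\cV_W$ is tilting on $W$, it follows that $\RHom(\cT',K)$ is zero only if $K$ is zero, and is bounded with finitely generated cohomology exactly when $K\in D^b(\coh\cW)$. By Lemma~\ref{vanishing}(iii) there are no higher extensions between any two special bundles. Hence $\cT'$ is tilting and gives an equivalence of bounded derived categories. Any other special bundle is a perfect complex with no higher extensions to or from $\cT'$, so it lies in $\mathrm{add}\,\cT'$. As $R$ is complete, Krull--Schmidt finishes the proof of (i).

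(ii) Let $\cM$ and $\cN$ be special. By Lemma~\ref{vanishing}(ii) and (iii), both $\RG(\cM^\vee\otimes\cN)$ and $\RG(\cN^\vee\otimes\cM\otimes\omega)$ are concentrated in degree zero. The second is the $\omega_R$-dual of the first, so $\Hom(\cM,\cN)$ is a CM $R$-module. Taking $\cM=\cO$ shows that $H^0(\cN)$ is CM. Thus $\Hom(\cM,\cN)\to\Hom_R(H^0(\cM),H^0(\cN))$ is a map of reflexive modules which is bijective over $U$, and so it is bijective.

(iii) The required number is the number of simple $A$-modules. By (i) this is the rank of the Grothendieck group of sheaves supported on the closed fibre of $\cW$. That group is generated by the structure sheaves of the $t$ curves and the simple sheaves $\C_p\otimes\omega^j$. The curves are rational and their union is connected, so the class $\mathrm{pt}=\sum_{j=0}^{n_p-1}[\C_p\otimes\omega^j]$ does not depend on $p$. We are left with the curves, the class $\mathrm{pt}$, and the $\C_p\otimes\omega^j$ with $0<j<n_p$.

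To see that these are independent, apply $\chi(L\otimes-)$ for line bundles $L$. As $R$ is complete, a non-exceptional curve germ through a closed point of $W$ is a closed divisor on $W$. Germs through general points of the exceptional curves give line bundles which detect the coefficients of the curves. Germs through $p$ give line bundles with any prescribed character at $p$ and trivial character elsewhere, and these together with $\cO$ separate the remaining classes.
\end{proof}

We call $A$ the \emph{reconstruction algebra of $W$}. Let $e\in A$ be the idempotent of the summand $\cO$, so that $eAe=R$ and $eA=H^0(\cT)$. Let $\omega_A=\Hom_R(A,\omega_R)$, an $A$-bimodule.

\begin{defin}
A central deformation of $A$ over a local Artinian $\C$-algebra $B$ is a flat $B$-algebra $A_B$, with an isomorphism $A_B\otimes_B\C\cong A$, such that $R_B:=eA_Be$ is commutative. We denote the functor of isomorphism classes of central deformations by $\Def(A)$.
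\end{defin}

Here $e$ also denotes a lift of the idempotent, and the choice is irrelevant since any two lifts are conjugate. The ring $R_B$ is a flat deformation of $R$, so there is a map $\Def(A)\to\Def(R)$. The word central is justified by Lemma~\ref{central} below.

\begin{thm}\label{deformations}
Let $W$ be a partial resolution of a rational surface singularity with $K_W$ ample, and let $A$ be its reconstruction algebra. Then
\[
W\cong\Proj\bigoplus_{j\geq0}e\,\omega_A^{\otimes_Aj}\,e ,
\]
and there is an isomorphism of functors $\QG(W)\cong\Def(A)$ over $\Def(R)$.
\end{thm}
\begin{proof}
Duality gives a bimodule isomorphism $\omega_A\cong\Hom(\cT,\cT\otimes\omega)$. Since $\cT\otimes\omega$ is also a tilting bundle with endomorphism ring $A$, composition gives a quasi-isomorphism
\[
\RHom(\cT,\cT\otimes\omega)\otimes_A^{\mathbf L}\RHom(\cT\otimes\omega,\cT\otimes\omega^{j+1})\to\RHom(\cT,\cT\otimes\omega^{j+1}).
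\]
For $j\geq0$ all three $\RHom$ complexes are concentrated in degree zero, by Lemma~\ref{vanishing}. By induction the derived tensor powers of $\omega_A$ are concentrated in degree zero, and the tensor algebra of $\omega_A$ is
\begin{equation}\label{tensor}
\Pi:=\bigoplus_{j\geq0}\omega_A^{\otimes_Aj}\cong\bigoplus_{j\geq0}\Hom(\cT,\cT\otimes\omega^j).
\end{equation}
Hence $e\Pi e=\bigoplus H^0(\omega^j)$, which proves the first statement and shows that $\cW=\sProj e\Pi e$. Moreover $\cT$ is the sheaf associated to the graded $e\Pi e$-module $e\Pi$. We now construct maps in both directions.

\emph{From geometry to algebra.} Let $\cW_B$ be a flat deformation of $\cW$. Since $\Ext^1(\cT,\cT)=\Ext^2(\cT,\cT)=0$, the bundle $\cT$ lifts uniquely to a bundle $\cT_B$, and $\End(\cT_B)$ is flat over $B$ with special fibre $A$. Its corner at $e$ is $H^0(\cO_{\cW_B})$, which is commutative. This defines $\Phi\colon\QG(W)\to\Def(A)$ over $\Def(R)$.

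\emph{From algebra to geometry.} Let $A_B$ be a central deformation. By Lemma~\ref{central} it is a finite $R_B$-algebra. Let $\omega_{R_B}$ be the relative canonical module, put $\omega_{A_B}=\Hom_{R_B}(A_B,\omega_{R_B})$, and let $\Pi_B$ be the tensor algebra of $\omega_{A_B}$ over $A_B$.

Since $A$ is a CM $R$-module, $\omega_{A_B}$ is flat over $B$ with special fibre $\omega_A$. So applying $-\otimes^{\mathbf L}_B\C$ to the $j^{th}$ derived tensor power of $\omega_{A_B}$ gives that of $\omega_A$, which is concentrated in degree zero. A right bounded complex of $B$-modules with this property is quasi-isomorphic to a flat module. Hence $\Pi_B$ is a flat deformation of $\Pi$.

We claim that $e\Pi_Be$ is commutative. By \eqref{tensor} and flatness, each graded piece of $\Pi_B$ is an iterated extension of torsion-free $R$-modules, so it embeds in its sections over the punctured spectrum $U_B$. On $U_B$ the module $eA_B$ is a vector bundle with endomorphism algebra $A_B$, and the trace pairing identifies $\omega_{A_B}$ with $A_B\otimes\omega_{R_B}$. So $e\Pi_Be$ restricts to the tensor algebra of the line bundle $\omega_{R_B}|_{U_B}$, which proves the claim. Therefore
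\[
\Psi(A_B):=\sProj e\Pi_Be
\]
is a flat deformation of $\cW$.

\emph{The composite $\Phi\Psi$.} The graded $e\Pi_Be$-module $e\Pi_B$ is flat over $B$ with special fibre $e\Pi$. So it defines a vector bundle $\cT_B$ on $\Psi(A_B)$ which lifts $\cT$. Right multiplication gives a homomorphism $A_B\to\End(\cT_B)$ of flat $B$-algebras. It is the identity on special fibres, and so is an isomorphism.

\emph{The composite $\Psi\Phi$.} Let $A_B=\End(\cT_B)$ come from $\cW_B$, and let $\omega_B$ be the relative dualizing line bundle. By Lemma~\ref{vanishing}, for $j\geq0$ the module $\Hom(\cT_B,\cT_B\otimes\omega_B^j)$ is flat over $B$ with special fibre $\Hom(\cT,\cT\otimes\omega^j)$. In particular $\Hom(\cT_B,\cT_B\otimes\omega_B)$ and $\omega_{A_B}$ both have depth two. They agree over $U_B$, so they are isomorphic bimodules. The induced map
\[
\Pi_B\to\bigoplus_{j\geq0}\Hom(\cT_B,\cT_B\otimes\omega_B^j)
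\]
lifts \eqref{tensor}, so it is an isomorphism. Thus $e\Pi_Be=\bigoplus H^0(\omega_B^j)$. The natural morphism $\cW_B\to\sProj e\Pi_Be$ of flat $B$-stacks is an isomorphism on special fibres, and hence is an isomorphism.
\end{proof}

\begin{lemma}\label{central}
If $A_B$ is a central deformation, then $A_B\to\End_{R_B}(eA_B)$ is an isomorphism. In particular $A_B$ is a finite $R_B$-algebra.
\end{lemma}
\begin{proof}
We use induction on the length of $B$. The case $B=\C$ is Theorem~\ref{tilting}(ii). If $B\to B'$ is a surjection with one-dimensional kernel, then by flatness $0\to A\to A_B\to A_{B'}\to0$ is exact. It maps to the exact sequence
\[
0\to\End_R(eA)\to\End_{R_B}(eA_B)\to\End_{R_{B'}}(eA_{B'}).
\]
The two outer maps are bijective, hence so is the middle one.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{main}
Let $G\leq\GL(2,\C)$ be finite and small, and let $R=\C[[x,y]]^G$. Take any irreducible component of $\Def(R)_{\mathrm{red}}$, let $W$ be its P-resolution, with $t$ exceptional curves, and put $I=I_W$.\\
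\textnormal{(i)} The set $I$ contains the trivial representation and has $1+t+\sum_p(n_p-1)$ elements. The algebra $A_I$ determines $W$, and is derived equivalent to $\cW$.\\
\textnormal{(ii)} The space $\Def(A_I)$ is smooth, and $\Def(A_I)\to\Def(R)$ is the normalization of the given component. In particular different components give different sets $I$.\\
\textnormal{(iii)} Let $\mathbf A$ be the semiuniversal central deformation of $A_I$, so that $\mathbf R=e\mathbf Ae$ is the total space over the normalized component. Then $\mathbf A\cong\End_{\mathbf R}(e\mathbf A)$ is a CM $\mathbf R$-module and has finite global dimension.
\end{thm}
\begin{proof}
By Theorem~\ref{tilting}(ii), $A_I$ is the reconstruction algebra of $W$. So (i) and (ii) follow from Theorems~\ref{tilting}, \ref{deformations} and \ref{ksb}.

For (iii), let $P$ be the base, a power series ring. The algebra $\mathbf A$ is the limit of the deformations over the Artinian quotients of $P$. It is flat over $P$ with CM special fibre, so it is CM, and $\mathbf A\cong\End_{\mathbf R}(e\mathbf A)$ by Lemma~\ref{central}. Taking the limit of the algebras $\Pi_B$ in each degree and applying $\sProj e(-)e$ gives a stack $\mathbf W$, proper over $\mathbf R$ and flat over $P$, with special fibre $\iota\colon\cW\to\mathbf W$. It carries a bundle $\mathbf T$ lifting $\cT$, and $\RHom(\mathbf T,\mathbf T)=\mathbf A$ by the theorem on formal functions.

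The stack $\mathbf W$ is regular. Indeed its closed points lie on $\cW$, and only the singular points of $\cW$ need attention. At such a point the index one cover is a hypersurface $g=0$ with $g$ invariant, so the constant term of the equation is one of the parameters of the local $\mathbb Q$-Gorenstein deformation. By Theorem~\ref{ksb} this parameter is part of a coordinate system of $P$, so the total space is regular there.

Now let $S$ be the sum of the simple $\mathbf A$-modules. It is an $A_I$-module, so $S=\RHom(\cT,K)=\RHom(\mathbf T,\iota_*K)$ for some $K\in D^b(\coh\cW)$. The sheaf $\iota_*\cT$ has a Koszul resolution by copies of $\mathbf T$. Hence $\iota_*K$ lies in the localizing subcategory generated by $\mathbf T$, on which $\RHom(\mathbf T,-)$ is fully faithful. Thus $\Ext^k_{\mathbf A}(S,S)=\Ext^k_{\mathbf W}(\iota_*K,\iota_*K)$, which vanishes for $k\gg0$ since $\mathbf W$ is regular. As $\mathbf A$ is finite over a complete local ring, it has finite global dimension.
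\end{proof}

\begin{remark}
If $J\supseteq I_W$ then a central deformation of $A_J$ restricts to one of the corner $A_{I_W}$, so it can only move $R$ inside the component of $W$. In particular the central deformations of the whole skew group ring lie in the intersection of all the components. So when there is more than one component, representations have to be discarded in order to see any of them.
\end{remark}

\section{The reconstruction algebra over the Artin component}
In this section $R$ is again any rational surface singularity, and we deform the relations of $\Lambda$. Fix \emph{any} minimal presentation of $\Lambda$, with quiver $Q$. By Theorem~\ref{quiver} the relations fall into three sets: the cycles $\cS_{\mathrm{cyc}}$ at vertices other than $\star$, the relations $\cS_{\mathrm{out}}$ from $\star$ to another vertex, and the cycles $\cS_\star$ at $\star$. We write $t$ and $h$ for the tail and head of an arrow or relation.

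Let $\MM$ be the moduli space of representations of $Q$, with no relations, which have dimension $1$ at $\star$ and $z_i$ at $i$ and are generated from $\star$. It is smooth, and projective over the affine quotient. It carries tautological bundles $V_\star=\cO$ and $V_i$, and there is an exact sequence
\begin{equation}\label{tangent}
0\to\bigoplus_{i\neq\star}\sHom(V_i,V_i)\to\bigoplus_{\text{arrows }a}\sHom(V_{ta},V_{ha})\to T_\MM\to0 .
\end{equation}
We base change $\MM$ to the completion of the affine quotient at its origin. Its closed points are then the nilpotent representations, and every relation $r$ converges to a section of $\sHom(V_{tr},V_{hr})$.

By \cite{KarmazynGIT}, $X$ with the bundle $\cV$ is the fine moduli space of $\star$-generated $\Lambda$-modules of this dimension vector. In other words $X\subseteq\MM$ is the zero scheme of all the relations, and $V_i|_X=\cV_i$. (No $R$-linearity has to be imposed, since the centre $R$ acts by scalars on a family generated by a line bundle at $\star$.)

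\begin{defin}\label{family}
Let $H$ be the vector space with one coordinate $\lambda_r$ for each $r\in\cS_{\mathrm{cyc}}$, so $\dim H=\sum(b_i-1)$. Define $\cX\subseteq\MM\times H$ by
\[
r=\lambda_r\cdot\mathrm{id}\quad\mbox{for all }r\in\cS_{\mathrm{cyc}},\qquad\quad r=0\quad\mbox{for all }r\in\cS_{\mathrm{out}} .
\]
No condition is imposed for $r\in\cS_\star$. Unless stated otherwise we also complete at $0\in H$.
\end{defin}

\begin{thm}\label{artin}
For any rational surface singularity and any minimal presentation of $\Lambda$, the following hold.\\
\textnormal{(i)} The relations $\cS_{\mathrm{cyc}}\cup\cS_{\mathrm{out}}$ cut out $X\subseteq\MM$ as the zero scheme of a regular section of a vector bundle. Hence $\cX\to H$ is a flat deformation of $X$.\\
\textnormal{(ii)} The Kodaira--Spencer map identifies $H$ with a complement to $H^1(T_X(-\log E))$ in $H^1(T_X)$. Adding $h^1(T_X(-\log E))$ further parameters, as coefficients of fixed combinations of paths in the equations, gives the semiuniversal deformation of $X$.\\
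\textnormal{(iii)} The endomorphism ring of the tautological bundle on $\cX$ is a flat deformation of $\Lambda$. It is presented by the relations in Definition~\ref{family} together with suitable lifts of those in $\cS_\star$.\\
\textnormal{(iv)} If $R=\C[[x,y]]^G$ then $\cX\to H$ is itself semiuniversal, so it is the simultaneous resolution over the Weyl group cover of the Artin component. If the presentation is homogeneous then no completion is needed: $\cX\to H$ is a smooth morphism of varieties, and it simultaneously resolves the flat deformation $\Spec H^0(\cO_\cX)\to H$ of $\C^2/G$.
\end{thm}
\begin{proof}
(i) The relations in question form a section $s$ of
\[
\cE=\bigoplus_{r\in\cS_{\mathrm{cyc}}\cup\cS_{\mathrm{out}}}\sHom(V_{tr},V_{hr}).
\]
By Theorem~\ref{quiver} and \eqref{tangent},
\begin{align*}
\dim\MM-\rk\cE&=\sum_{i\neq j}z_iz_j\,E_i\cdot E_j+\sum_iz_i\big(a_i+(c_i)_--(c_i)_+\big)-\sum_ib_iz_i^2\\
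&=Z^2+\sum_i z_ia_i-\sum_i z_ic_i=2 .
\end{align*}
At a closed point of $\MM$ all arrows into $\star$ vanish, since otherwise some nontrivial cycle at $\star$ would act invertibly. So the relations $\cS_\star$ hold there automatically, and the zero scheme of $s$ has the same closed points as $X$. In Lemma~\ref{transverse} below we show that the derivative of $s$ is surjective at these points. Thus the zero scheme of $s$ is regular of dimension two at every closed point. It contains $X$, so it equals $X$. Flatness follows because the equations of $\cX$ restrict to a regular sequence on the special fibre.

(ii) Let $\lambda\in H$ and consider the corresponding deformation of $X$ over $\C[\varepsilon]/(\varepsilon^2)$. The image of its class in $H^1(N_{E_i/X})$ is the obstruction to lifting $E_i$. Suppose this vanishes. Then $E_i$ lifts, and $\cO_{E_i}(-1)$ lifts to a line bundle $F$ on the lifted curve. By Theorem~\ref{wunram}, $\cV_j|_{E_i}$ is trivial for $j\neq i$, whilst $\cV_i|_{E_i}=\cO(1)\oplus\cO^{z_i-1}$. So the spaces $H^0(V_j\otimes F)$ form a representation of $Q$ which is free of rank one over $\C[\varepsilon]/(\varepsilon^2)$ at $i$ and is zero elsewhere. A relation $r$ at $i$ acts on it as zero, because $Q$ has no loops. It also acts as $\varepsilon\lambda_r$, and so $\lambda_r=0$.

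Hence $H\to\bigoplus H^1(N_{E_i/X})$ is injective, and it is bijective by dimension. With \eqref{log} this gives the first claim. For the second, \eqref{tangent} and $\Ext^1(\cV,\cV)=0$ give $H^1(T_\MM|_X)=0$. By (i) the normal bundle of $X$ is $\cE|_X$, so the connecting map
\[
H^0(\cE|_X)=\bigoplus_{r}\Hom(\cV_{tr},\cV_{hr})\to H^1(T_X)
\]
is surjective. Up to sign it sends $\sigma$ to the class of the deformation $s=\varepsilon\sigma$. Long paths map to zero since $H^1(T_X)$ has finite length. So we can choose finite combinations of paths $\sigma_k$ whose classes, together with $H$, give a basis of $H^1(T_X)$. The family $s=\lambda+\sum\mu_k\sigma_k$ is flat as in (i) and has bijective Kodaira--Spencer map. It is semiuniversal by Theorem~\ref{res}.

(iii) Since $\Ext^1(\cV,\cV)=0$, this ring is flat over $H$ with special fibre $\Lambda$. By Nakayama's lemma it is a quotient of $\C\hat Q[[\lambda]]$. By flatness every relation of $\Lambda$ lifts to the kernel, and any set of lifts generates the kernel as a closed ideal. For $\cS_{\mathrm{cyc}}$ and $\cS_{\mathrm{out}}$, Definition~\ref{family} supplies such lifts.

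(iv) The first claim follows from (ii), Theorem~\ref{res} and the vanishing of the first term in \eqref{log}. For a homogeneous presentation, the arrows and the $\lambda_r$ have positive degree. So $\C^*$ acts on the uncompleted $\cX$, and every nonempty closed invariant subset meets the fibre over the origin of the affine quotient. Hence smoothness over $H$, and the equality of $\cX_0$ with the minimal resolution of $\C^2/G$, follow from (i). By graded Nakayama $\RG(\cO_\cX)$ is a free $\C[H]$-module in degree zero, with special fibre $\C[x,y]^G$. Its fibre at $\lambda$ is therefore $H^0(\cO_{\cX_\lambda})$. This is a two-dimensional domain, because its associated graded ring is $\C[x,y]^G$. So the projective morphism from the smooth surface $\cX_\lambda$ to its spectrum is birational.
\end{proof}

It remains to prove the lemma. For $\SL(2,\C)$ the single relation at $\star$ follows from the others by taking traces. In general there are $-Z^2-1$ relations at $\star$, and we show that they are redundant by recognizing a trivial bundle.

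\begin{lemma}\label{transverse}
With notation as above, the derivative of $s$ is surjective at every closed point of $X$.
\end{lemma}
\begin{proof}
All the relations together form a section of $\cF=\cE\oplus\cO^{|\cS_\star|}$ whose zero scheme is the regular scheme $X$. So the derivative of this section embeds the normal bundle $N$ of $X$ as a subbundle of $\cF|_X$. Let $\cQ=\cF|_X/N$. We must show that $N\to\cE|_X$ is surjective, or equivalently that $\cO_X^{|\cS_\star|}\to\cQ$ is surjective.

\emph{Step 1: $\cQ$ has degree zero on every $E_j$.} The bundles $\sHom(V_i,V_i)$ have degree zero, and the arrows $i\to k$ and $k\to i$ make opposite contributions to \eqref{tangent}. So by Theorem~\ref{quiver}, on $E_j$ we have $\deg\cF=(c_j)_+$ and $\deg T_\MM=(c_j)_--a_j$. Hence
\[
\deg N=\deg T_\MM-(2-b_j)=(c_j)_-+c_j=(c_j)_+=\deg\cF .
\]

\emph{Step 2: the relations with tail $\star$ generate $\cQ$.} Any finite dimensional representation $L$ of $\Lambda$ has the standard exact sequence
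\begin{equation}\label{standard}
\bigoplus_{\text{relations }r}L_{tr}\otimes P_{hr}\to\bigoplus_{\text{arrows }a}L_{ta}\otimes P_{ha}\to\bigoplus_{\text{vertices }v}L_v\otimes P_v\to L\to0 ,
\end{equation}
where $P_v$ is the projective at $v$. Its terms are exact functors of $L$. If $L=S_i$ with $i\neq\star$, then \eqref{standard} begins the minimal projective resolution, so its first map is injective by Theorem~\ref{quiver}. By induction on length the same is true whenever $L_\star=0$. Applying $\Hom(-,L')$ to the first map gives
\[
d_{L,L'}\colon\bigoplus_a\Hom(L_{ta},L'_{ha})\to\bigoplus_r\Hom(L_{tr},L'_{hr}),
\]
and so the cokernel of $d_{L,L'}$ is $\Ext^2_\Lambda(L,L')$ whenever $L_\star=0$.

Let $x\in X$ be a closed point and $L=\cV|_x$ its representation. Then $d_{L,L}$ is the derivative of the relations, so its cokernel is $\cQ|_x$. The arrows into $\star$ vanish on $L$, so the spaces $L_i$ with $i\neq\star$ form a subrepresentation $L^\circ$. Restricting the first variable to $L^\circ$ maps $d_{L,L}$ onto $d_{L^\circ,L}$, and kills precisely the summands with tail $\star$. Hence the quotient of $\cQ|_x$ by the image of the summands with tail $\star$ is $\Ext^2_\Lambda(L^\circ,L)$.

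The equivalence $\RG(\cV\otimes-)$ sends $\cO_x$ to $L$ and $\cO_{E_i}(-1)$ to $S_i$. So $L^\circ$ corresponds to an iterated extension $F$ of the sheaves $\cO_{E_i}(-1)$. Such a sheaf has no subsheaf supported at a point, and therefore by Serre duality
\[
\Ext^2_\Lambda(L^\circ,L)=\Ext^2_X(F,\cO_x)=\Hom_X(\cO_x,F)^*=0 .
\]
As this holds at every closed point, we have a surjection
\begin{equation}\label{surj}
\cO_X^{|\cS_\star|}\oplus\bigoplus_i\cV_i^{\oplus(c_i)_+}\to\cQ .
\end{equation}

\emph{Step 3: $\cQ$ is trivial.} By \eqref{surj} we can choose sections of $\cQ$ which form a basis at one closed point. By Step 1 we have $\det\cQ\cong\cO_X$, so their determinant is an element of $R$. It does not lie in $\mathfrak m$, so it is a unit and the sections form a basis everywhere.

Finally, $\cV_i$ is globally generated and has no trivial summand, so every map $\cV_i\to\cO_X$ has image in $\mathfrak m\cO_X$. By Step 3 the second summand of \eqref{surj} therefore maps to zero at every closed point. So the first summand surjects onto $\cQ$, as required.
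\end{proof}

\begin{remark}
The proof shows that $\dim\MM-\dim\cX=\sum(b_i-1)(z_i^2-1)+\sum z_i(c_i)_+$. If $Z$ is reduced then $c_i+2$ is the valency of the vertex $i$, so this difference vanishes exactly for cyclic quotients. In that case $\cX=\MM$, which is the simultaneous resolution of \cite{MakonziA}. For every other group the quiver without relations is too large, and Definition~\ref{family} is the correction needed to the prediction made there. Leaving $\cS_{\mathrm{out}}$ undeformed agrees with the treatment of the canonical relation in \cite{MakonziDet}.
\end{remark}

\section{Moduli Examples}
We first use Section 4 to write down a dihedral simultaneous resolution, and then compute special representations for some components which have none.

\begin{example}
Consider the dihedral group $\mathbb D_{5,3}$. Its dual graph is $D_4$, with one outer curve changed to a $(-3)$-curve. In the notation of \cite[\S5]{WemyssD2}, the arrows $a,b,c,d$ point to the middle vertex from $\star$, the two outer $(-2)$-curves and the $(-3)$-curve respectively. The arrows $A,B,C,D$ point back, and $k_1$ goes from the $(-3)$-curve to $\star$. The dimension vector is $2$ in the middle and $1$ elsewhere. The relations at $\star$ are $aA=0$ and $aDk_1=aCcA$, and we forget them. By Theorem~\ref{artin} the versal simultaneous resolution is the moduli space of $\star$-generated representations with
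\[
\begin{array}{c}
bB=\lambda_1\qquad cC=\lambda_2\qquad dD=\lambda_3\\
Aa-Dd-Bb+Cc=\lambda_4\\
k_1aD-dBbD=\lambda_5 .
\end{array}
\]
Here we can watch the forgotten relations reappear. Taking the trace and the determinant of the $2\times2$ matrix equation $Aa+Cc=Dd+Bb+\lambda_4$ gives
\begin{align*}
aA&=\lambda_1-\lambda_2+\lambda_3+2\lambda_4=:\lambda_0 ,\\
aDk_1-aCcA&=\lambda_5+(\lambda_1+\lambda_4)(\lambda_3+\lambda_4)-\lambda_0\lambda_2 .
\end{align*}
These are the lifts in Theorem~\ref{artin}(iii). Unlike in the preprojective case, they are not all linear in the parameters.
\end{example}

\begin{example}
Consider $\mathbb D_{7,4}$, whose dual graph is $D_4$ with one outer curve changed to a $(-4)$-curve. Let $U_1$ be the rank two special CM module of the middle curve, and $W_1$ the special CM module of the $(-4)$-curve. The P-resolution of the Artin component keeps only the $(-4)$-curve, and its special modules are $R$ and $W_1$.

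A second P-resolution $W$ keeps only the middle curve. It has one point of index two, so there are three indecomposable $W$-special modules. By Remark~\ref{dominated} two of them are $R$ and $U_1$, and we claim that the third is $\omega_R$. We need $H^1(\omega^{-1})=0$. It is enough to check this for the line bundle $\cO_X(-K_X-E')$, where $E'$ is the $(-4)$-curve, since its direct image has finite colength in $\cO_W(-K_W)$. Subtract in turn the middle curve, the two outer $(-2)$-curves, and the middle curve again. At each step the bundle has degree $-1$ on the curve being subtracted, so $H^1$ is unchanged. The final bundle is nef, so $H^1=0$. Hence this component is, after normalization, the space of central deformations of $\End_R(R\oplus U_1\oplus\omega_R)$.
\end{example}

\begin{example}
The group $\frac1{19}(1,7)$ has $\frac{19}{7}=[3,4,2]$ and three P-resolutions \cite[\S3]{KSB}. Write $j$ for the module of power series of weight $j$. Wunram's specials for the three curves are $7,2,1$, and $\omega_R$ is $11$. With contracted curves in brackets, we claim that the three components are as follows.
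\[
\begin{array}{c|c}
W&I_W\\ \hline
3-4-[2]&\{0,2,7\}\\
3-[4]-2&\{0,1,4,7\}\\
{[4]}-1-[5,2]&\{0,3,6,11,14\}
\end{array}
\]
By Theorem~\ref{tilting}(iii) the sets have the right sizes, so we only need to check that their members are special. In the first two rows Remark~\ref{dominated} deals with everything except the module $4$. This comes from the globally generated line bundle of degrees $(0,2,0)$ on $X$. Its dual on $W$ is the direct image of the line bundle of degrees $(-1,2,-1)$, which has $H^1=0$ as in the previous example.

In the last row $W$ is not dominated by $X$. It is toric, with one exceptional curve $C$ and two further invariant divisors $D_0$ and $D_1$, where
\[
D_0\cdot C=\tfrac14,\qquad D_1\cdot C=\tfrac19,\qquad C^2=-\tfrac{19}{36},\qquad K_W\cdot C=\tfrac16 .
\]
The \v Cech complex of the two toric charts shows that a divisor has nonzero $H^1$ only if it is linearly equivalent to $-\alpha D_0-\beta D_1+\gamma C$ with $\alpha,\beta\geq1$ and $\gamma\geq0$. For $-kK_W$ this requires $6k=9\alpha+4\beta+19\gamma$, which is impossible when $k\leq4$. So $\cO,\omega,\dots,\omega^4$ are special, and their weights are $0,11,3,14,6$. Apart from the trivial one, none of these representations is special in Wunram's sense.
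\end{example}

\begin{thebibliography}{IKWY15}
\bibitem[AH11]{AH}
D.~Abramovich and B.~Hassett, \emph{Stable varieties with a twist}, Classification of algebraic varieties, Eur. Math. Soc., 2011, 1--38.

\bibitem[Art74]{Artin}
M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem[Aus86]{Auslander}
M.~Auslander, \emph{Rational singularities and almost split sequences}, Trans. Amer. Math. Soc. \textbf{293} (1986), 511--531.

\bibitem[BC94]{BC}
K.~Behnke and J.~A.~Christophersen, \emph{M-resolutions and deformations of quotient singularities}, Amer. J. Math. \textbf{116} (1994), 881--903.

\bibitem[BKR88]{BKR}
K.~Behnke, C.~Kahn and O.~Riemenschneider, \emph{Infinitesimal deformations of quotient surface singularities}, Banach Center Publ. \textbf{20} (1988), 31--66.

\bibitem[BO01]{BO}
A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. \textbf{125} (2001), 327--344.

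\bibitem[CS98]{CS}
H.~Cassens and P.~Slodowy, \emph{On Kleinian singularities and quivers}, Singularities (Oberwolfach, 1996), Progr. Math. \textbf{162}, Birkh\"auser, 1998, 263--288.

\bibitem[CBH98]{CBH}
W.~Crawley-Boevey and M.~P.~Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. \textbf{92} (1998), 605--635.

\bibitem[Hac04]{Hacking}
P.~Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. \textbf{124} (2004), 213--257.

\bibitem[HP14]{HP}
L.~Hille and M.~Perling, \emph{Tilting bundles on rational surfaces and quasi-hereditary algebras}, Ann. Inst. Fourier \textbf{64} (2014), 625--644.

\bibitem[IKWY15]{IKWY}
M.~Kalck, O.~Iyama, M.~Wemyss and D.~Yang, \emph{Frobenius categories, Gorenstein algebras and rational surface singularities}, Compos. Math. \textbf{151} (2015), 502--534.

\bibitem[Kar15]{KarmazynDef}
J.~Karmazyn, \emph{Deformations of algebras defined by tilting bundles}, arXiv:1505.04049 (2015).

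\bibitem[Kar17]{KarmazynGIT}
\bysame, \emph{Quiver GIT for varieties with tilting bundles}, Manuscripta Math. \textbf{154} (2017), 91--128.

\bibitem[Kaw02]{KawamataFlip}
Y.~Kawamata, \emph{Francia's flip and derived categories}, Algebraic geometry, de Gruyter, 2002, 197--215.

\bibitem[Kaw21]{KawamataSOD}
\bysame, \emph{Semi-orthogonal decomposition and smoothing}, arXiv:2112.14452 (2021).

\bibitem[KSB88]{KSB}
J.~Koll\'ar and N.~I.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988), 299--338.

\bibitem[Kro89]{Kronheimer}
P.~B.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem[Lau73]{Laufer}
H.~B.~Laufer, \emph{Taut two-dimensional singularities}, Math. Ann. \textbf{205} (1973), 131--164.

\bibitem[Lip69]{Lipman}
J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

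\bibitem[Mak22]{MakonziA}
B.~Makonzi, \emph{The Artin component and simultaneous resolution via reconstruction algebras of type $A$}, arXiv:2208.11966 (2022).

\bibitem[Mak23]{MakonziDet}
\bysame, \emph{Deformations and simultaneous resolution of determinantal surfaces}, arXiv:2309.02982 (2023).

\bibitem[Min12]{Minamoto}
H.~Minamoto, \emph{Ampleness of two-sided tilting complexes}, Int. Math. Res. Not. (2012), 67--101.

\bibitem[Rie98]{Riemenschneider}
O.~Riemenschneider, \emph{Cyclic quotient surface singularities: constructing the Artin component via the McKay-quiver}, RIMS K\^oky\^uroku \textbf{1033} (1998), 163--171.

\bibitem[TU22]{TU}
J.~Tevelev and G.~Urz\'ua, \emph{Categorical aspects of the Koll\'ar--Shepherd-Barron correspondence}, arXiv:2204.13225 (2022).

\bibitem[Tom26]{Tomonaga}
R.~Tomonaga, \emph{Tilting bundles and modifying modules in relative dimension one}, arXiv:2611.07987 (2026).

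\bibitem[Ueh26]{Uehara}
H.~Uehara, \emph{Special Cohen--Macaulay sheaves on partial resolutions of rational surfaces singularities}, arXiv:2609.30645 (2026).

\bibitem[VdB04]{VdB}
M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004), 423--455.

\bibitem[Wah79]{Wahl}
J.~Wahl, \emph{Simultaneous resolution of rational singularities}, Compositio Math. \textbf{38} (1979), 43--54.

\bibitem[Wem07]{WemyssA}
M.~Wemyss, \emph{Reconstruction algebras of type $A$}, arXiv:0704.3693 (2007).

\bibitem[Wem08]{WemyssGL2}
\bysame, \emph{The $\GL(2,\C)$ McKay correspondence}, arXiv:0809.1973 (2008).

\bibitem[Wem09a]{WemyssD1}
\bysame, \emph{Reconstruction algebras of type $D$ (I)}, arXiv:0905.1154 (2009).

\bibitem[Wem09b]{WemyssD2}
\bysame, \emph{Reconstruction algebras of type $D$ (II)}, arXiv:0905.1155 (2009).

\bibitem[Wun88]{Wunram}
J.~Wunram, \emph{Reflexive modules on quotient surface singularities}, Math. Ann. \textbf{279} (1988), 583--598.
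\end{thebibliography}
\end{document}
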